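\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{abstract}
We run the forest fire dynamics of R\'ath and T\'oth on large tori of any dimension $d \ge 1$. Edges appear at rates comparable to $|x-y|^{-d-\alpha}$, and lightning strikes each vertex at rate $\lambda$. For $0<\alpha \le 1/100$ we prove that the stationary state is self-organized critical, and we determine its exponents. Uniformly in $\lambda$, the cluster of a given vertex has at least $k$ vertices with probability of order $k^{-1/2}$, up to a cutoff of order $\lambda^{-2}$. The mean cluster size is of order $\lambda^{-1}$, and the fire that burns a typical vertex has size of order $\lambda^{-2}$. The long edges may have arbitrarily small total rate.

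Letting $\lambda \to 0$, we obtain a stationary forest fire process on $\ZZ^d$ in which a cluster burns exactly when it becomes infinite. It is a lattice counterpart of Crane's stationary process on an infinite tree, and its clusters have the same tail exponent as his steady state cluster.
\end{abstract}

\title[Critical exponents for long-range forest fires]{Self-organized criticality and critical exponents for long-range forest fires on $\ZZ^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

In a forest fire model, clusters grow steadily and are destroyed by rare lightning strikes. Drossel and Schwabl \cite{DS} predicted that, as the lightning rate tends to zero, the stationary state becomes critical without the tuning of any parameter. In this paper we prove this prediction, with exact exponents, for a class of long-range models on $\ZZ^d$.

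The rigorous evidence for the prediction has come from the complete graph. R\'ath and T\'oth \cite{RT} showed that the hydrodynamic limit of the mean field model remains critical after gelation. The local structure of that limit was described in \cite{CFT, CRY}, and \cite{RSY} gives an account of more recent mean field work. Crane \cite{Crane} identified the \emph{steady state cluster}, which has at least $k$ vertices with probability of order $k^{-1/2}$. He realized it in a stationary process on an infinite tree, in which clusters burn at the moment they become infinite. R\'ath and T\'oth singled out the existence of such dynamics on $\ZZ^d$ as the main open problem of the subject.

The known results on lattices point in a different direction. Infinite-volume processes and stationary laws exist for each positive lightning rate \cite{Durre, Stahl}. In one dimension the nearest-neighbour model fills up as this rate tends to zero \cite{BJ, BF}. In the plane, the nearest-neighbour process that burns infinite clusters does not exist when started from the empty state \cite{KMS}; see also \cite{BN}. Large simulations of the planar model contradict the scaling laws that were first proposed for it \cite{Grassberger}. In high dimensions it is known that percolation recovers from a single fire \cite{ADKS}. We know of no earlier proof that the stationary state of a forest fire model on $\ZZ^d$ has a tight cluster size distribution with an exact power-law tail.

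Here is the model. Write $|x|$ for the supremum norm. Let $J$ be a symmetric function on $\ZZ^d$ with $J(0)=0$ and
\begin{equation}\label{E: kernel}
c_J |x|^{-d-\alpha} \le J(x) \le C_J |x|^{-d-\alpha} \qquad (x \ne 0),
\end{equation}
for some positive constants $c_J$ and $C_J$. We choose the unit of time so that $\sum_x J(x) \le 1$. We transfer $J$ to the torus $\TT = (\ZZ/N\ZZ)^d$ by summing over each non-zero residue class. Then \eqref{E: kernel} holds for the torus distance, with constants independent of $N$. Each edge $e = xy$ between two vertices of $\TT$ receives \emph{arrivals} at rate $J_e = J(x,y) := J(x-y)$, and an arrival makes it open. Each vertex is struck by lightning at rate $\lambda$. When that happens all the vertices of its open cluster \emph{burn}, and all the edges of the cluster are closed. These Poisson processes are independent. We write $\PP$ for the stationary law and $\cC_x$ for the cluster of $x$.

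\begin{theorem}\label{T: main}
Let $d \ge 1$ and $0 < \alpha \le 1/100$. There are positive constants $c, C, \lambda_0$, depending only on $J$, such that the following hold whenever $0<\lambda \le \lambda_0$ and $N \ge \lambda^{-100}$ is a power of two.
\begin{enumerate}
\item For $1 \le k \le c\lambda^{-2}$,
\[ c\,k^{-1/2} \le \PP(|\cC_0| \ge k) \le C k^{-1/2}. \]
The upper bound holds for all $k \ge 1$.
\item The rate $\lambda\, \EE|\cC_0|$ at which a given vertex burns lies between $c$ and $1$.
\item For $0 < \epsilon < 1$, the rate at which a given vertex burns in a fire of size outside $[\epsilon \lambda^{-2}, \epsilon^{-1}\lambda^{-2}]$ is at most $C\sqrt{\epsilon}$.
\end{enumerate}
\end{theorem}

No condition is placed on the size of $c_J$. The theorem therefore covers the nearest-neighbour model supplemented by arbitrarily rare long edges.

To state the second result, suppose that each edge of $\ZZ^d$, of any length, has a locally finite set of arrival times, and each vertex has a locally finite set of burning times. Call an edge \emph{open at time $t$} if it has an arrival at some $s \le t$ and neither endpoint burns in $[s,t]$. Define \emph{open at time $t^-$} in the same way, using $s<t$ and $[s,t)$.

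\begin{theorem}\label{T: limit}
Let $d \ge 1$ and $0 < \alpha \le 1/100$. There is a random family of arrival times and burning times on $\ZZ^d$, invariant under translations of space and time, with the following properties.
\begin{enumerate}
\item The arrivals are independent Poisson processes of rates $J_e$. The arrivals after any time $t$ are independent of the history up to time $t$.
\item Almost surely, for all $x$ and $t$, the vertex $x$ burns at time $t$ if and only if its cluster at time $t^-$ is infinite. Every vertex burns infinitely often.
\item At any fixed time, $c\,k^{-1/2} \le \PP(|\cC_0| \ge k) \le Ck^{-1/2}$ for all $k \ge 1$.
\item Almost surely, each fire has at most $r^{1/6}$ vertices within distance $r$ of any one of its vertices, for all sufficiently large powers of two $r$.
\end{enumerate}
Every subsequential limit as $\lambda \to 0$ of the stationary processes in Theorem~\ref{T: main} has these properties.
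\end{theorem}

The condition $\alpha \le 1/100$ plays the part of an assumption of high dimension, and it is surely not optimal. For ordinary long-range percolation, mean field exponents are expected when $d > 3\min(\alpha,2)$. We do not treat the purely nearest-neighbour model, and we do not prove that the limit in Theorem~\ref{T: limit} is unique.

For ordinary percolation, the exponent $1/2$ follows from the triangle condition \cite{BA}. For long-range models this condition has been verified by the lace expansion \cite{HHS} and by non-perturbative arguments \cite{H3}. Those methods use a translation-invariant product measure. The stationary forest fire is instead percolation in a random environment of vertex ages, which is produced by the fires themselves. We have no mixing estimate for this environment, and no way to exclude rare regions in which it is supercritical.

We get around this by estimating the \emph{rate} at which vertices enter bad configurations. Stationarity says that pairs of clusters of size about $k$ must merge at a rate of order $1/k$ per vertex (\S\ref{S: stationary}). If large clusters met as often as independent ones do, this would give $\PP(|\cC_0| \ge k)^2 \le C/k$. In \S\ref{S: contacts} we bound from above the rate at which large clusters merge. In \S\ref{S: sparse} we deduce that only a small flow of vertices ever passes through clusters that are locally dense. In \S\ref{S: sizes} we show that sparse clusters meet as often as independent ones do, whatever the environment, and we sum over the scale above which a cluster is sparse. Theorem~\ref{T: limit} is proved in \S\ref{S: limit}.

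\section{The stationary state}\label{S: stationary}

Throughout, $\lambda \le \lambda_0 \le 1/2$ and $N \ge \lambda^{-100}$. The letters $c$ and $C$ denote positive constants depending only on $J$. A \emph{scale} is a power of two between $1$ and $N$, and sums over $r$ or $\rho$ run over scales. We write $B(x,r)$ for the closed ball of radius $r$. By \emph{mass transport} we mean the identity $\EE\sum_x f(0,x) = \EE\sum_x f(x,0)$, which holds for every random $f \ge 0$ whose law is invariant under diagonal translations.

\subsection{Ages}

Let $\omega$ be the graph of open edges. The \emph{age} $a_x$ of a vertex is the time since it last burned. For $e=xy$ put $a_e = \min(a_x,a_y)$. The next lemma is due to Crane, R\'ath and Yeo \cite{CRY} on the complete graph.

\begin{lemma}\label{L: ages}
Given the ages, the edges are independent, and $e$ is open with probability $p_e = 1 - \exp(-a_e J_e)$.
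\end{lemma}

\begin{proof}
Start from the empty graph with all ages zero, and condition on the strikes and on the vertex sets that they have burned. The stated form of the conditional law is preserved between strikes. At a strike, the event that the burned set is $A$ depends only on the edges with an endpoint in $A$. These are all closed afterwards and have age zero, and the law of the other edges is unchanged.

The graph and the ages forget their initial values after any interval in which every vertex is struck and no edge arrives. They therefore converge in total variation to their stationary law, which has the same form.
\end{proof}

We write $\PP_a$ for the conditional law given the ages. Note that $p_{xy} \le a_x J(x,y)$ and that $\PP(a_0 > t) \le e^{-\lambda t}$.

\subsection{Balance equations}

For an event $\cE$ determined by the current graph and ages, let
\[ \Phi(\cE) = \lambda\, \EE\big[\,|\cC_0| \one_\cE\,\big]. \]
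This is the rate at which the origin burns while $\cE$ holds. Put $\varphi = \lambda\,\EE|\cC_0|$. A \emph{life} is the interval between two consecutive burning times of the origin. Call $\cE$ \emph{persistent} if, once it holds, it holds for the rest of the current life.

Given $0<h \le 1$, colour each vertex green independently with probability $1-e^{-h}$. Call a set green if it contains a green vertex. A set $A$ is green with probability $g(A) = 1-e^{-h|A|}$. Define
\[ M(h) = \EE\, g(\cC_0), \qquad Q(h) = \sum_y J(y)\, \EE\big[g(\cC_0)\,g(\cC_y)\one(y \notin \cC_0)\big]. \]

\begin{lemma}\label{L: balance}
We have $\varphi \le 1$ and
\begin{equation}\label{E: balance}
Q(h) = 2\lambda\, \EE\big[(1-e^{-h})|\cC_0| - g(\cC_0)\big] \le 2h .
\end{equation}
For every persistent event $\cE$,
\begin{equation}\label{E: life}
\EE\Big[\one_\cE\, e^{-h|\cC_0|} \sum_{z \in \cC_0}\sum_{y \notin \cC_0} J(z,y)\, g(\cC_y)\Big] \le \Phi(\cE).
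\end{equation}
\end{lemma}

\begin{proof}
Mergers decrease the number of clusters at rate at most $1/2$ per vertex. Fires increase it at rate $\varphi - \lambda$ per vertex. Hence $\varphi \le 1$.

Next consider the sum of $g(A)$ over all clusters $A$. A merger of $A$ and $A'$ decreases it by $g(A)g(A')$. The burning of $A$ increases it by $(1-e^{-h})|A| - g(A)$. Equating the mean rates gives \eqref{E: balance}.

The left side of \eqref{E: life} is the mean rate at which mergers decrease $\one_\cE e^{-h|\cC_0|}$. The total decrease during a life is at most $1$, and it is zero unless $\cE$ holds at the end of that life.
\end{proof}

Equation \eqref{E: balance} is a lattice form of the stationary Burgers equation of \cite{RT}. Identities of this kind are known in physics as constant flux relations \cite{CRZ}. We will often use the consequence
\begin{equation}\label{E: Markov}
\PP(|\cC_0| \ge k) \le \frac{1}{\lambda k}
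\end{equation}
of the bound $\varphi \le 1$.

\subsection{A preliminary tail bound}

For a scale $r$, let $U_r$ be the law of the difference of two independent uniform points of a cube of side $r$ in $\TT$. It is supported on $B(0,r)$, and
\begin{equation}\label{E: U}
U_r(y) \le r^{-d}, \qquad U_r(y) \le C r^{\alpha} J(y) \quad (y \neq 0).
\end{equation}
If $(f_x)$ is a translation-invariant random field, then $\sum_y U_r(y)\EE[f_0f_y]$ is the mean square of the average of $f$ over a cube. Hence
\begin{equation}\label{E: Jensen}
\sum_y U_r(y)\,\EE[f_0 f_y] \ge (\EE f_0)^2 .
\end{equation}

\begin{lemma}\label{L: crude}
For all $k>0$ we have $\PP(|\cC_0| \ge k) \le Ck^{-1/3}$.
\end{lemma}

\begin{proof}
Let $k$ be a power of two. Put $f_x = \one(k \le |\cC_x| < 2k)$ and $p = \EE f_0$. If $k^2 > N$ then $p \le k^{-1/3}$ by \eqref{E: Markov}. Otherwise apply \eqref{E: Jensen} with $r = k^2$, and split the sum according to whether $y \in \cC_0$. By \eqref{E: U} and \eqref{E: balance},
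\[ p^2 \le C k^{2\alpha} Q(1/k) + 2k r^{-d}p \le Ck^{2\alpha-1} + 2p/k . \]
So $p \le Ck^{-1/3}$ in this case too. Now sum over powers of two.
\end{proof}

\section{Contacts between large clusters}\label{S: contacts}

For a scale $r$, let $\omega^r$ consist of the open edges of length at most $r$, and let $\cK^r_x$ be the cluster of $x$ in $\omega^r$. Put
\[ M_r(h) = \EE\, g(\cK^r_0), \qquad Q_r(h) = \sum_{|y| \le r} J(y)\, \EE\big[g(\cK^r_0)\,g(\cK^r_y)\one(y \notin \cK^r_0)\big]. \]
Thus $\cK_x^N = \cC_x$, $M_N = M$ and $Q_N = Q$.

\begin{lemma}\label{L: contacts}
For all scales $r$ and all $0 < h \le 1$,
\[ Q_r(h) \le C h^{1/3} M_r(h) \qquad \text{and} \qquad Q(h) \le C h^{1/2} M(h). \]
\end{lemma}

The first half of the proof is the argument of Aizenman, Kesten and Newman \cite{AKN}, in the form of Hutchcroft's two-ghost inequality \cite{H1, H2}. That argument gives nothing for edges of small age, so we treat them separately.

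\begin{proof}
We work in $\omega^r$, consider only edges of length at most $r$, and write $\cK_x$ for $\cK_x^r$. Call an edge a \emph{contact} if its endpoints lie in distinct green clusters. Then $Q_r$ is the expected sum of $J_e$ over the contacts at the origin. Fix $0<b \le 1$ and write $Q_r = Q' + Q''$, where $Q'$ counts the contacts with $a_e \ge b$.

\emph{Edges of age at least $b$.} Put $w_e = J_e\one(a_e \ge b)$. For a cluster $K$, define
\[ H(K) = \sum_{e \text{ touching } K} w_e\Big(\one(e \text{ closed}) - \frac{1-p_e}{p_e}\one(e \text{ open})\Big). \]
The event that some green cluster touches $e$ is independent of the state of $e$. On that event exactly one green cluster touches $e$, unless $e$ is a contact, in which case $e$ is closed and two do. So the sum of $H(K)$ over green clusters has the same expectation as the sum of $w_e$ over contacts. Dividing by the number of vertices gives
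\[ Q' = 2\,\EE\big[f(T)H(\cK_0)\big], \qquad \text{where } T = |\cK_0| \text{ and } f(u) = \frac{1-e^{-hu}}{u}. \]

Explore $\cK_0$ one vertex at a time, revealing at each step the unrevealed edges at that vertex. Let $Z_j$ be the sum of the terms of $H(\cK_0)$ revealed in the first $j$ steps, so that $Z_j = H(\cK_0)$ for $j \ge T$. Under $\PP_a$ this is a martingale. Since $w_e^2(1-p_e)/p_e \le J_e/b$, each step has conditional variance at most $1/b$. So $\EE Z_j^2 \le \EE[T \wedge j]/b$.

Let $\Delta_j = f(j)-f(j+1)$. From $f(u) = \int_0^h e^{-tu}dt$ we get $0 \le \Delta_j \le \min(h^2,j^{-2})$. Using $\EE Z_j = 0$, the Cauchy--Schwarz inequality and $\PP(T>j) \le \EE[T \wedge j]/j$, we find
\[ \EE\big[f(T)Z_T\big] = -\sum_{j \ge 1}\Delta_j\, \EE\big[Z_j \one(T>j)\big] \le \sum_{j \ge 1} \Delta_j \frac{\EE[T \wedge j]}{\sqrt{bj}} . \]
As $\EE[T \wedge j] \le 2\max(j,1/h)M_r$, it follows that $Q' \le C\sqrt{h/b}\;M_r$.

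\emph{Edges of age less than $b$.} By symmetry,
\[ Q'' \le 2\sum_{|x| \le r} J(x)\,\PP(a_0<b \text{ and } 0x \text{ is a contact}). \]
The case in which the origin itself is green contributes at most $2hM_r$. In the remaining case there is an open edge $0z$ such that $x$ and $z$ lie in distinct green clusters of the graph with the origin deleted. Under $\PP_a$ that graph is independent of the edges at the origin. When $a_0<b$, the edge $0z$ is open with probability at most $bJ(z)$, and the origin is isolated with probability at least $e^{-1}$. Comparing these two possibilities gives
\[ Q'' \le 2hM_r + Cb\sum_{u \ne 0}(J*J)(u)\,\EE\big[g(\cK_0)\,g(\cK_u)\one(u \notin \cK_0)\big]. \]

The last sum is at most $M_r$, and the choice $b = h^{1/3}$ proves the first inequality. By \eqref{E: kernel} we have $(J*J)(u) \le CJ(u)$ for $u \neq 0$. So when $r=N$ the last sum is at most $CQ$. Taking $b$ to be a small constant proves the second inequality.
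\end{proof}

\section{Fires are sparse}\label{S: sparse}

\subsection{Clusters of short edges}

If too many vertices lay in large clusters of short edges, then longer edges would join these clusters into much larger ones, contradicting Lemma~\ref{L: crude}. Coarse-graining arguments of this type are familiar in long-range percolation; see \cite{Berger}.

\begin{lemma}\label{L: static}
For every scale $r$ and all $1 \le s \le r^{1/12}$,
\[ \PP(|\cK_0^r| \ge s) \le C r^{1/80}/s . \]
\end{lemma}

\begin{proof}
We may assume that $r$ is large, and by \eqref{E: Markov} that $r^{1/80} < 1/\lambda$. Round $s$ up to an integer, so that $s \le 2r^{1/12}$. Suppose for a contradiction that
\[ \mu := \PP(|\cK_0^r| \ge s) \ge r^{1/80}/s . \]
Then $s \ge r^{1/80}$ and $\mu \ge r^{-1/12}/2$.

Call a vertex \emph{old} if its age is at least $1/8$, and \emph{young} otherwise. Explore $\cK_0^r$ one vertex at a time. The number $Y$ of young vertices discovered in one step has conditional exponential moment $\EE e^Y \le \exp((e-1)/8)$. So, outside an event of probability $Ce^{-s/4}$, the following holds for every $t$ with $s \le t \le |\cK_0^r|$: at least half of the first $t$ vertices explored are old.

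Taking $t = |\cK_0^r|$ and using mass transport gives
\[ \PP(0 \text{ is old},\ |\cK_0^r| \ge s) \ge \mu/2 - Ce^{-s/4}. \]
Now take $t=s$. With probability at least $\mu/3$, the origin is old and $\cK_0^r$ has at least $s/2$ old vertices within distance $sr$ of it.

Let $L$ be the power of two in $[r^{9/8}, 2r^{9/8})$. Then $L \le 2\lambda^{-90} \le N$. Partition $\TT$ into cubes of side $L$. A \emph{group} is the set of old vertices of one cluster of $\omega^r$ in one cube, provided that this set has at least $s/2$ elements. Since $sr = o(L)$, the expected proportion of vertices that belong to groups is at least $\mu/4$. Call a cube \emph{rich} if its groups contain at least $\mu L^d/8$ vertices in total. The expected proportion of vertices that belong to groups in rich cubes is at least $\mu/8$.

Condition on the ages and on $\omega^r$. Consider a rich cube whose groups contain $V$ vertices in total. Since $V \ge c\,r^{9d/8-1/12}$, we have $V \ge 4(2r+1)^d$. If the groups are not all in one cluster of $\omega$, then some union of $j \ge 1$ groups contains at most $V/2$ vertices and has no open edge to the other groups. Each vertex of this union is at distance more than $r$ from at least $V/4$ vertices of the other groups. So for a given union the probability is at most
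\[ \exp(-c\,jsV L^{-d-\alpha}) \le \exp(-c\,j s\mu L^{-\alpha}) \le \exp(-c\,j r^{1/800}). \]
There are at most $L^{dj}$ unions of $j$ groups. Hence, with conditional probability at least $1/2$, all the groups of the cube lie in one cluster.

It follows that $\PP(|\cC_0| \ge \mu L^d/8) \ge \mu/16$. Lemma~\ref{L: crude} now gives $\mu^4 \le CL^{-d}$, so $\mu \le Cr^{-9/32}$. This contradicts $\mu \ge r^{-1/12}/2$.
\end{proof}

\begin{definition}
We say that $\cK^r_x$ is \emph{light} if it has at most $r^{1/12}$ vertices, all of age at most $r^{1/6}$.
\end{definition}

\begin{lemma}\label{L: light}
For every scale $r$ we have $\Phi(\cK_0^r \text{ is not light}) \le Cr^{-1/70}$.
\end{lemma}

\begin{proof}
Take $h = r^{-1/12}$ and write $\cK_x = \cK_x^r$. By mass transport, mergers increase $g(\cK_0)$ at the mean rate
\[ \EE\Big[\,|\cK_0|\,e^{-h|\cK_0|}\sum_{|y| \le r} J(y)\,g(\cK_y)\one(y \notin \cK_0)\Big] \le \frac{Q_r(h)}{h}. \]
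Fires decrease it at a mean rate of at least $\lambda\,\EE[\,|\cC_0|\,g(\cK_0)] - h\varphi$. The two rates are equal, so Lemma~\ref{L: contacts} gives
\[ \Phi(|\cK_0| > 1/h) \le 2\lambda\,\EE\big[\,|\cC_0|\,g(\cK_0)\big] \le 2h + Ch^{-2/3}M_r(h). \]
By Lemma~\ref{L: static},
\[ M_r(h) \le h\int_0^{1/h}\PP(|\cK_0|>s)\,ds \le Chr^{1/80}\log(2r). \]
Since $\frac1{36} - \frac1{80} > \frac1{70}$, we obtain $\Phi(|\cK_0|>r^{1/12}) \le Cr^{-1/70}$.

A life that ends at an age greater than $t$ lasts longer than $t$, so $\Phi(a_0>t) \le 1/t$. By mass transport, the rate at which the origin burns while $\cK_0$ has at most $r^{1/12}$ vertices, one of them older than $r^{1/6}$, is therefore at most $r^{1/12-1/6}$.
\end{proof}

\subsection{Connections that need a long edge}

A light cluster of long edges is unlikely to contain any prescribed vertex. The point of the next lemma is that this holds for every choice of the ages.

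Fix the ages. Call a random graph on $\TT$ \emph{admissible} if its edges are independent and each edge $e$ is present with probability at most $1-\exp(-(a_e+1)J_e)$. We define clusters and lightness for such a graph as we did for $\omega$, using the fixed ages. For a scale $\rho \le N/2$, let
\[ \cL_\rho(y,z) = \big\{ z \in \cK_y^{2\rho}\setminus \cK_y^{\rho} \ \text{ and } \ \cK_y^{2\rho} \text{ is light}\big\}. \]

\begin{lemma}\label{L: long edge}
For any ages and any admissible random graph, the probability of $\cL_\rho(y,z)$ is at most $C\rho^{1/3-d}$.
\end{lemma}

\begin{proof}
On this event there is a self-avoiding open path from $y$ to $z$ whose edges have length at most $2\rho$, and one of its edges $e$ is longer than $\rho$. Close $e$. In the resulting graph, $\cK_y^{2\rho}$ and $\cK_z^{2\rho}$ are light, and $e$ joins a vertex of the first to a vertex of the second.

Any given graph has at most $(2\rho)^{1/6}$ edges $e$ that are longer than $\rho$ and have this property. For each of them, the odds of being open are at most
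\[ \exp\big(((2\rho)^{1/6}+1)J_e\big)-1 \le C\rho^{1/6-d}. \]
Summing over graphs and edges gives the result.
\end{proof}

\begin{lemma}\label{L: return}
For every $y$ we have $\Phi(\cL_\rho(0,y)) \le C\rho^{5/12-d}$.
\end{lemma}

\begin{proof}
Write $\cL = \cL_\rho(0,y)$. Each burning of the origin while $\cL$ holds ends an interval of time on which $\cL$ holds. Such an interval can begin only with an arrival. Hence
\[ \Phi(\cL) \le \sum_e J_e\,\PP(\omega \notin \cL,\ \omega \cup e \in \cL). \]

Let $\eta = (2\rho)^{-1/12}$, and let $\sigma$ contain each edge $e$ independently with probability $1-e^{-\eta J_e}$. Suppose that $\omega \notin \cL$ and $\omega \cup e \in \cL$. Let $W$ be the set $\cK_0^{2\rho}$ computed in $\omega \cup e$. Then $e$ touches $W$, and $|W| \le 1/\eta$. So with probability at least $c\eta J_e$, the edge $e$ is the only edge of $\sigma$ that touches $W$.

In that case $\omega \cup \sigma \in \cL$, and $W$ is also the set $\cK_0^{2\rho}$ computed in $\omega \cup \sigma$. In particular these events are disjoint for distinct $e$. Therefore $\Phi(\cL) \le C\eta^{-1}\PP(\omega \cup \sigma \in \cL)$. Given the ages, $\omega \cup \sigma$ is admissible, so Lemma~\ref{L: long edge} applies.
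\end{proof}

\subsection{Regular vertices}

\begin{definition}
Let $r$ be a scale. A vertex $x$ is \emph{$r$-regular} if, for every scale $\rho \ge r$,
\begin{enumerate}
\item $\cK_x^\rho$ is light, and
\item $\cC_x \cap B(x,\rho)$ has at most $\rho^{1/6}$ vertices, all of age at most $\rho^{1/3}$.
\end{enumerate}
\end{definition}

Regularity is preserved when edges are removed. The event that the origin is not $r$-regular is persistent. We will use the following consequence of condition (2). For $\rho \ge r$,
\begin{equation}\label{E: count}
\text{a cluster has at most $C\rho^{1/6}$ $r$-regular vertices in any ball of radius $\rho$.}
\end{equation}
Indeed, these vertices all lie within distance $2\rho$ of any one of them.

\begin{proposition}\label{P: regular}
For every scale $r$ we have $\Phi(0 \text{ is not $r$-regular}) \le Cr^{-1/70}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L: light}, the failures of condition (1) have total rate at most $Cr^{-1/70}$. Suppose that (1) holds at all scales at least $r$, but that (2) fails at some scale $\rho \ge r$. Then $\rho^2<N$, since otherwise (2) would follow from the lightness of $\cC_0 = \cK_0^N$. Since $\cK_0^{\rho^2}$ is light, some vertex $y \in \cC_0 \cap B(0,\rho)$ lies outside it. So $\cL_{\rho'}(0,y)$ holds for some scale $\rho' \ge \rho^2$. By Lemma~\ref{L: return}, the total rate of these events is at most
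\[ C\sum_{\rho \ge r}\rho^d \sum_{\rho' \ge \rho^2} (\rho')^{5/12-d} \le C\sum_{\rho \ge r}\rho^{5/6-d} \le Cr^{-1/6}. \qedhere \]
\end{proof}

\section{The cluster size distribution}\label{S: sizes}

\subsection{Avoiding a given set}

The two lemmas in this subsection hold for arbitrary fixed ages. They take the place of the triangle condition in the argument of Barsky and Aizenman \cite{BA}.

\begin{lemma}\label{L: two point}
For any admissible random graph, any scale $r$ and any vertex $z$,
\[ \sum_y U_r(y)\,\mathrm{Prob}(y \text{ is $r$-regular and } z \in \cC_y) \le C(r+|z|)^{-3/5}. \]
\end{lemma}

\begin{proof}
By \eqref{E: U} and \eqref{E: count}, the sum is at most $Cr^{1/6-d}$. This suffices when $|z| \le 3r^{13/12}$.

Now let $|z| > 3r^{13/12}$ and $|y| \le r$. A light cluster $\cK_y^\rho$ lies in $B(y,\rho^{13/12})$. So if $y$ is $r$-regular and $z \in \cC_y$, then $z \notin \cK_y^r$. Moreover $\cL_\rho(y,z)$ holds for some scale $\rho$ with $(2\rho)^{13/12} \ge |y-z| \ge |z|/2$. Summing the bound of Lemma~\ref{L: long edge} over these scales gives at most $C|z|^{-8/13}$, and $8/13 > 3/5$.
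\end{proof}

For $A \subset \TT$ and $y \notin A$, let $M_y^A$ be the $\PP_a$-probability that $y$ is joined to a green vertex by an open path that avoids $A$. For $z \in A$ put
\[ F_z(A) = \sum_{y \notin A} J(z,y)M_y^A . \]

\begin{lemma}\label{L: avoid}
For every scale $r$ and every set $A$ containing the origin,
\begin{multline*}
\sum_y U_r(y)\,\PP_a(y \text{ is $r$-regular and $\cC_y$ is green}) \\
\le Cr^{\alpha}F_0(A) + C\sum_{z \in A}(r+|z|)^{-3/5}\big(h + a_zF_z(A)\big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of vertices outside $A$ that are joined to a green vertex by an open path avoiding $A$. By \eqref{E: U}, the event $y \in \Gamma$ contributes at most $Cr^\alpha F_0(A)$.

Suppose that $y \notin \Gamma$ and $\cC_y$ is green. Follow an open path from $y$ to a green vertex. Stop at the first vertex $z$ that is green or has an open edge to $\Gamma$. The path has not entered $\Gamma$, so $z \in A$ by the definition of $\Gamma$. Let $\omega'$ be obtained from $\omega$ by removing the edges that touch $\Gamma$. Then $y$ is joined to $z$ in $\omega'$. If $y$ is $r$-regular in $\omega$, it is $r$-regular in $\omega'$.

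Now condition on $\Gamma$. The event that $\Gamma$ equals a given set depends only on the colours outside $A$ and on the edges that touch that set and avoid $A$. So $\omega'$ is admissible. It is independent of the colour of $z$ and of the edges from $z$ to $\Gamma$. The conditional probability that $z$ is green or has an open edge to $\Gamma$ is at most
\[ h + a_z\sum_{w \in \Gamma}J(z,w), \]
and this quantity has mean $h + a_zF_z(A)$. Apply Lemma~\ref{L: two point} to $\omega'$ and sum over $z \in A$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{P: upper}
For all $k \ge 1$ we have $\PP(|\cC_0| \ge k) \le Ck^{-1/2}$.
\end{proposition}

\begin{proof}
For $k \ge \lambda^{-2}$ this is \eqref{E: Markov}. Fix $k \le \lambda^{-2}$ and put $h = 1/k$. Call a cluster \emph{medium} if its size lies in $[k,2k)$. It suffices to show that
\[ p := \PP(\cC_0 \text{ is medium}) \le Ck^{-1/2}. \]

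The \emph{type} of a vertex is the least scale $r$ for which it is $r$-regular, if there is one. A vertex has a type whenever its whole cluster is light at scale $N$. We have $2k \le N^{1/12}$, so a vertex in a medium cluster can lack a type only if that cluster contains a vertex older than $N^{1/6}$. By mass transport, this happens to the origin with probability at most
\[ 2k\exp(-\lambda N^{1/6}) \le C\lambda \le Ck^{-1/2}. \]

Let $\theta_r = c_1r^{-1/500}$, with $c_1$ chosen so that the sum of $\theta_r$ over all powers of two is $1/2$. Let $\nu_r$ be the set of vertices of type $r$ whose cluster is medium and contains at least $\theta_rk$ vertices of type $r$. Put $\mu_r = \PP(0 \in \nu_r)$. In a medium cluster, at most half of the vertices have a type and lie in none of the sets $\nu_r$. Hence
\begin{equation}\label{E: types}
p \le 2\sum_r \mu_r + Ck^{-1/2}.
\end{equation}

Write $F_z = F_z(\cC_0)$. By Lemma~\ref{L: ages}, $F_z$ is the conditional expectation of $\sum_{y \notin \cC_0}J(z,y)g(\cC_y)$ given the ages and the cluster $\cC_0$ with its edges. These data determine the types of the vertices of $\cC_0$. Apply \eqref{E: life} to the sure event and use mass transport. This gives $\EE[\,|\cC_0|\,e^{-h|\cC_0|}F_0] \le 1$, so
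\begin{equation}\label{E: flux all}
\EE\big[F_0\one(\cC_0 \text{ is medium})\big] \le C/k .
\end{equation}
For $r \ge 2$, apply \eqref{E: life} to the event that the origin is not $(r/2)$-regular. Mass transport and Proposition~\ref{P: regular} give
\[ \EE\big[e^{-h|\cC_0|}F_0\;\#\{x \in \cC_0 : x \text{ has type } r\}\big] \le Cr^{-1/70}. \]
Therefore
\begin{equation}\label{E: flux type}
\EE\big[F_0\one(0 \in \nu_r)\big] \le \frac{Cr^{-1/70}}{\theta_rk}.
\end{equation}
By \eqref{E: flux all} this also holds for $r=1$.

Let $m_y = \PP_a(y \in \nu_r)$. A medium cluster is green with probability at least $1/2$. So $m_y$ is at most twice the probability appearing in Lemma~\ref{L: avoid}. That lemma holds for every set $A$ containing the origin. We apply it with $A = \cC_0$, multiply by $\one(0 \in \nu_r)$ and take expectations. Together with \eqref{E: Jensen}, this gives
\begin{align*}
\mu_r^2 \le \sum_y U_r(y)\,\EE[m_0m_y]
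&\le Cr^\alpha\,\EE\big[F_0\one(0 \in \nu_r)\big] \\
&\quad + C\,\EE\Big[\one(0 \in \nu_r)\sum_{z \in \cC_0}(r+|z|)^{-3/5}(h+a_zF_z)\Big].
\end{align*}
By mass transport, the last expectation equals
\[ \EE\Big[(h+a_0F_0)\sum_{x \in \cC_0 \cap \nu_r}(r+|x|)^{-3/5}\Big]. \]
Each $x$ in this sum is $r$-regular and lies in the cluster of the origin, so $a_0 \le C(r+|x|)^{1/3}$. By \eqref{E: count} and \eqref{E: flux all}, the expectation is at most
\[ C\,\EE\big[(h+F_0)\one(\cC_0 \text{ is medium})\big]\sum_{\rho \ge r}\rho^{1/3+1/6-3/5} \le \frac{Cr^{-1/10}}{k}. \]
Combining this with \eqref{E: flux type} and $\alpha \le 1/100$, we obtain
\[ \mu_r^2 \le \frac{C}{k}\big(r^{\alpha - 1/70+1/500} + r^{-1/10}\big) \le \frac{Cr^{-1/500}}{k}. \]
The scales are powers of two, so $\sum_r\mu_r \le Ck^{-1/2}$. The result follows from \eqref{E: types}.
\end{proof}

\subsection{The lower bound and the sizes of fires}

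\begin{proof}[Proof of Theorem~\ref{T: main}]
By Proposition~\ref{P: upper} there is a constant $K$ with $\PP(|\cC_0| \le K) \ge 1/2$. Take $\lambda_0$ small enough that $N > K$. While $|\cC_0| \le K$, the cluster grows at a rate bounded below by a positive constant. It can grow in this way at most $K$ times in one life. Hence $K\varphi \ge c$. With Lemma~\ref{L: balance}, this proves (2).

By \eqref{E: balance} and Lemma~\ref{L: contacts},
\[ 2(1-e^{-h})\varphi = Q(h) + 2\lambda M(h) \le (C\sqrt h + 2\lambda)M(h). \]
So $M(h) \ge c\sqrt h$ for $\lambda^2 \le h \le 1$. On the other hand, Proposition~\ref{P: upper} gives
\[ M(h) \le h\,\EE\big[\,|\cC_0| \wedge k\big] + \PP(|\cC_0| \ge k) \le Ch\sqrt k + \PP(|\cC_0| \ge k). \]
Take $h = \delta/k$, where $\delta$ is a sufficiently small constant and $k \le \delta\lambda^{-2}$. This gives the lower bound in (1). The upper bound is Proposition~\ref{P: upper}.

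For (3), Proposition~\ref{P: upper} gives
\[ \Phi(|\cC_0| \le \epsilon\lambda^{-2}) \le \lambda\,\EE\big[\,|\cC_0| \wedge \epsilon\lambda^{-2}\big] \le C\sqrt\epsilon . \]
The integrand in \eqref{E: balance} is non-negative, and it is at least $h|\cC_0|/4$ when $|\cC_0| \ge 4/h$. Since $M(h) \le h\,\EE|\cC_0| \le h/\lambda$, Lemma~\ref{L: contacts} gives
\[ \tfrac12 h\,\Phi(|\cC_0| \ge 4/h) \le Q(h) \le Ch^{3/2}/\lambda . \]
Now take $h = 4\epsilon\lambda^2$.
\end{proof}

\section{The limit of vanishing lightning rate}\label{S: limit}

\begin{proof}[Proof of Theorem~\ref{T: limit}]
Let $\lambda_n \to 0$, with tori as in Theorem~\ref{T: main}. Run the stationary processes for all real times, and identify the tori with boxes increasing to $\ZZ^d$. The arrival times of each edge and the burning times of each vertex are point processes of intensity at most $1$. So along a subsequence they converge jointly in law. Take any such subsequence, and use the Skorokhod representation to make the convergence almost sure. The invariance and property (1) pass to the limit.

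\emph{Arrivals and burning times do not coincide.} Let $e$ be an edge at $x$. In the $n$th process, arrivals on $e$ within time $\eta$ after a burning of $x$ occur at rate at most $\eta$. Just after an arrival on $e$, the cluster of $x$ has at least $2k$ vertices with probability at most $Ck^{-1/2}$. If it is smaller, then it is struck or receives another arrival within time $\eta$ with probability at most $4k\eta$. Let $\eta \to 0$ and then $k \to \infty$. We find that in the limit, almost surely no arrival on $e$ is a burning time of $x$.

\emph{Clusters at a fixed time converge.} If $a_0>t$, then every edge at the origin that had an arrival in the last $t$ units of time is open. The number of such edges tends to infinity with $t$, so the ages are tight by Proposition~\ref{P: upper}. Thus in the limit every vertex burns infinitely often. Also, arrivals at a vertex along edges longer than $\ell$ have rate at most $C\ell^{-\alpha}$, uniformly in $n$.

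These facts and the previous paragraph show that the set of open edges at a given vertex and time converges in probability. Cluster sizes are tight, so the cluster at a fixed time converges in probability to the limiting cluster. This proves (3). In particular, almost surely all clusters are finite at all rational times.

\emph{Whole clusters burn together.} Suppose that in the limit a finite connected set of edges is open at time $t^-$, and that one of its vertices burns at time $t$. Choose a rational $s<t$ at which these edges are open and such that none of their endpoints burns in $[s,t)$. For large $n$, the edges are open at time $s$ in the $n$th process. The first later burning of any of their endpoints burns them all, and it occurs at a time tending to $t$. So in the limit all the endpoints burn at time $t$.

The same approximation and Fatou's lemma transfer Proposition~\ref{P: regular} to the limit. That is, the rate at which the origin burns with more than $r^{1/6}$ vertices of its cluster in $B(0,r)$ is at most $Cr^{-1/70}$, for each power of two $r$. These rates are summable, so the Borel--Cantelli lemma gives (4).

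\emph{Infinite clusters burn.} Suppose that the cluster of $x$ at time $t^-$ is infinite and that $x$ does not burn at time $t$. By the previous step, no vertex of that cluster burns before $x$ next does. The cluster of $x$ is then infinite on an interval of time. That interval contains a rational time, which is impossible.

\emph{Only infinite clusters burn.} Fix $2 \le k<K$ and $\eta>0$. In the $n$th process, consider a life during which $|\cC_0| \ge k$ for a time less than $\eta$. One of three things happens in such a life.
\begin{itemize}
\item It ends with $|\cC_0|<K$. This occurs at rate at most $\lambda_nK$.
\item The size jumps from below $k$ to at least $K$. By mass transport this occurs at rate at most $k\,\PP(|\cC_0|>K-k)$.
\item The size enters $[k,K)$ and the cluster receives another arrival within time $\eta$. This occurs at rate at most $K\eta$.
\end{itemize}
The sum of these rates tends to zero if we let $n \to \infty$, then $\eta \to 0$, then $K \to \infty$. Hence in the limit each burning time $t$ of the origin is preceded by an interval on which the origin does not burn and its cluster has at least $k$ vertices. Since $k$ is arbitrary, the cluster at time $t^-$ is infinite. This completes the proof of (2).
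\end{proof}

\end{document}
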